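\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,geometry}

\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hilb}{Hilb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}

\begin{document}
\begin{abstract}
We prove equivariant resolution of singularities over an arbitrary field, with local complete intersections in place of regular varieties. The group is any affine group scheme of finite type. The resolution is an isomorphism over any given stable regular open subset, and the boundary is a union of stable Cartier divisors meeting properly. The method also shows that, over a perfect field, equivariant resolution in the usual sense for all smooth affine groups is equivalent to its special case concerning compactifications of groups of triangular matrices.
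\end{abstract}
\title{Equivariant resolution of singularities by complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section*{Introduction}
Hironaka proved resolution of singularities in characteristic zero in 1964. Later versions of his theorem are canonical: they leave the regular locus unchanged, and every group action lifts to the resolution. This is the form needed to compactify homogeneous spaces and torsors, or to desingularize quotient stacks.

In characteristic $p$ one has to use substitutes. Resolution is available in dimension three \cite{CP}, and has been announced in large characteristic \cite{PS}. The alterations of de Jong and Gabber \cite{dJ,ILO} are regular, but they change the function field. Their equivariant versions concern finite groups, and change the group as well. Macaulayfications \cite{Kaw,Ces}, which can be made normal \cite{Mac}, are birational, but a Cohen--Macaulay variety need not have a virtual tangent bundle.\\

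A local complete intersection does have one, and it satisfies the Riemann--Roch theorem. Haution \cite{Hau} observed that this suffices for questions of integrality. He obtained reduced Steenrod operations and a degree formula in any characteristic, assuming that cycles are generated by such varieties. The Steenrod operations at the characteristic have since been constructed and classified by homotopical methods \cite{Pri,AE,BH}. We return here to the underlying geometric question, in the presence of a group action.\\

Let an affine group scheme $G$ of finite type over a field act on an integral quasi-projective scheme $X$, with a linearized ample line bundle. Let $U \subset X$ be a nonempty stable regular open subscheme. We show that there is an equivariant projective morphism $X' \to X$, which is an isomorphism over $U$, such that $X'$ is an integral local complete intersection. Moreover $X' \smallsetminus U$ is a union of stable Cartier divisors whose local equations form regular sequences. The precise statement is Theorem~\ref{th:main}. The field may be finite or imperfect, the group may be wild or non-reduced, and the stabilizers are arbitrary.

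We do not obtain regular models, and we do not settle the question of \cite[Definition~5.5]{Hau} on regular alterations of degree prime to $p$. In the generality above even normal equivariant models do not exist (Example~\ref{ex:cusp}). For smooth groups over a perfect field, we prove that the existence of regular ones reduces to the case of equivariant compactifications of triangular groups (Theorem~\ref{th:reduction}).\\

The proof has two independent parts. The first treats triangular groups (Section~\ref{s:triangular}). We adjoin one variable at a time, close a finite set of polynomials under Euclidean division, and make them monomial in order of increasing degree. The polynomials are not semi-invariant, but the centres of the blow-ups are stable.

The second part changes the group (Section~\ref{s:frames}). A vector bundle trivialized over $U$ gives a rational map from its frame bundle to a compactification $Z$ of the structure group. For a suitable bundle this map becomes a smooth morphism after a modification, and then it suffices to resolve $Z$. We use this twice. A bundle made from the diagonal replaces $U$ by a single orbit (Section~\ref{s:main}). A bundle made from the functions on the group then replaces that group by a triangular one (Section~\ref{s:orbit}). The last section contains applications.\\

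\paragraph{\bf Origin of the methods} The induction along a fibration in lines is that of Bogomolov and Pantev \cite{BP}. Closing a set of polynomials under division comes from Cohen's decision procedure \cite{Coh}, and the expansions in Lemma~\ref{l:expansion} are modelled on MacLane's key polynomials \cite{ML}. Lemma~\ref{l:comparable} is well known, see \cite{Gow}. Flattening through the Hilbert scheme goes back to \cite{RG}, the valuation of a generic translate is used in \cite{LV}, and the computation in Section~\ref{s:main} is a form of N\'eron's smoothening \cite[Chapter~3]{BLR}.

\section{Notations}
We work over a field $k$. A \emph{group} is an affine group scheme of finite type over $k$.\\

\paragraph{\bf Varieties} A \emph{$G$-variety} is an integral scheme with an action of the group $G$, which admits an equivariant immersion into the projective space of a finite-dimensional representation. A \emph{modification} is an equivariant projective birational morphism of $G$-varieties. For example, the blow-up of a nonzero stable ideal is a modification.

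A \emph{triangular group} is a finite product of groups of invertible upper triangular matrices. Its finite-dimensional representations have complete stable flags. Since it is smooth and connected, the reduced irreducible components of a stable closed subscheme are stable.\\

\paragraph{\bf Pairs} A \emph{c.i.\ pair} $(X,D)$ consists of a local complete intersection scheme $X$ of finite type over $k$ and a finite family $D=(D_j)$ of effective Cartier divisors, such that at each point the local equations of the members through that point form a regular sequence. We write $|D|$ for the union of the members. A \emph{stratum} is an irreducible component of an intersection of members, the empty intersection being $X$. All these intersections are Cohen--Macaulay. Hence, if an effective Cartier divisor $C$ contains no stratum, adding it to the family gives a c.i.\ pair, denoted by $(X,D+C)$.

The property of being a c.i.\ pair is preserved by field extensions, and by pull-back along flat morphisms with local complete intersection fibres. It descends along such morphisms when they are surjective \cite{Avr}.

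A \emph{monomial divisor} is a sum $\sum a_jD_j$ with $a_j \geq 0$. Minima of monomial divisors are taken coefficientwise. Two monomial divisors $M,N$ are \emph{comparable} if $M-\min(M,N)$ and $N-\min(M,N)$ have disjoint supports. When $X$ is integral, a nonzero regular function $f$ is \emph{nondegenerate} if $\dv f=M+C$, where $M$ is monomial and $C$ is effective and contains no stratum.\\

\paragraph{\bf Valuation rings} A module over a valuation ring is flat if and only if it is torsion-free. A flat algebra of finite type over a valuation ring is finitely presented \cite[I, 3.4.7]{RG}.

\begin{definition}
Let $X$ be a $G$-variety, and $Y=(Y_1,\dots,Y_s)$ a family of stable closed subschemes different from $X$. A \emph{c.i.\ resolution} of $(X,Y)$ is a modification $f \colon X' \to X$ together with a c.i.\ pair $(X',D)$ with stable members, such that each $f^{-1}Y_i$ is a monomial divisor.

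Let $U=X\smallsetminus \bigcup Y_i$. The resolution is \emph{strong} if $f$ is an isomorphism over $U$ and $|D|=X' \smallsetminus f^{-1}U$.
\end{definition}

\section{Toric modifications}
Let $(X,D)$ be a c.i.\ pair with $X$ integral. Let $f$ be the blow-up of the intersection of two members $D_a,D_b$, with exceptional divisor $E$. We endow it with the family consisting of $E$, the strict transforms $f^*D_a-E$ and $f^*D_b-E$, and the pull-backs of the other members. A \emph{toric modification} is a finite sequence of such operations.

\begin{lemma}
\label{l:toric}
A toric modification $(X',D')$ of $(X,D)$ is a c.i.\ pair. Let $\tau$ be the generic point of one of its strata, and $\sigma \in X$ its image.
\begin{enumerate}[(i)]
\item The point $\sigma$ is the generic point of a stratum. In particular nondegenerate functions remain nondegenerate.
\item Let $x_1,\dots,x_s$ be local equations of the members through $\sigma$. The Laurent monomials in the $x_i$ which are units at $\tau$ have linearly independent residues over $\kappa(\sigma)$.
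\end{enumerate}
\end{lemma}
\begin{proof}
Near any point $\sigma \in X$, the morphism $(x_1,\dots,x_s) \colon X \to \A^s$ is flat with local complete intersection fibres. Blow-ups commute with flat base change. So, after shrinking $X$, we have $X'=X \times_{\A^s} T$ for a smooth toric variety $T$, and the nonempty members of $D'$ are pull-backs of its boundary divisors. Thus $(X',D')$ is a c.i.\ pair.

By flatness, $\tau$ lies over the generic point of a torus orbit $O \subset T$. This orbit maps to $0 \in \A^s$. Its preimage in $X'$ is therefore $X_0 \times O$, where $X_0$ is defined by $x_1,\dots,x_s$. As $\tau$ is a generic point of $X_0 \times O$, the point $\sigma$ is a generic point of $X_0$, and $\kappa(\tau)=\kappa(\sigma)(O)$. The monomials in (ii) restrict to distinct characters of the torus $O$, and these are linearly independent.
\end{proof}

\begin{lemma}
\label{l:comparable}
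Finitely many monomial divisors become pairwise comparable on some toric modification.
\end{lemma}
\begin{proof}
Comparability persists under toric modifications, so we consider two divisors, with difference $\sum \delta_jD_j$. Call $\{a,b\}$ \emph{bad} if $\delta_a\delta_b<0$ and $D_a$ meets $D_b$. Its \emph{weight} is $(|\delta_a|,|\delta_b|)$, where $|\delta_a| \geq |\delta_b|$. We must remove all bad pairs.

Blow up a bad pair of lexicographically maximal weight. This separates $D_a$ from $D_b$, and $E$ has coefficient $\delta_a+\delta_b$. If $E$ forms a bad pair with $D_c$, then $|\delta_b|<|\delta_a|$ and $\{a,c\}$ was bad, so $|\delta_c| \leq |\delta_b|$. Both entries of the new weight are thus smaller than $|\delta_a|$. We conclude by induction on the maximal weight and on the number of pairs attaining it.
\end{proof}

\section{Triangular groups}
\label{s:triangular}
In this section $B$ is a triangular group, and $(X,D)$ denotes a c.i.\ pair with stable members on a $B$-variety. We write $\langle f_1,\dots,f_r\rangle$ for the finite-dimensional $B$-module generated by regular functions $f_i$. A module of functions is \emph{monomial} if it generates the ideal of a monomial divisor.

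\begin{lemma}
\label{l:content}
Assume that $\langle f_1,\dots,f_r\rangle$ generates $\Oc(-M)$, with $M$ monomial. Let $\Sigma \subset X$ be a nonempty stable reduced closed subscheme. Then some $f_i$, viewed as a section of $\Oc(-M)$, does not vanish identically on $\Sigma$.
\end{lemma}
\begin{proof}
The sections of $\Oc(-M)$ vanishing on $\Sigma$ form a $B$-module, which does not generate $\Oc(-M)$.
\end{proof}

Let $\varphi$ be nondegenerate, with $\dv \varphi=M+C$. Consider a toric modification $X_1$ of $(X,D+C)$ all of whose centres are stable. Let $D_1$ be the resulting family with the strict transform of $C$ omitted. When $C$ is stable, we also allow $D_1$ to be the whole family. In both cases the members of $D_1$ are stable.

\begin{lemma}
\label{l:expansion}
Let $f$ be nondegenerate on $(X,D)$. Assume that
\[
af=\sum_m c_m\varphi^m,
\]
where $m$ runs over a finite set of nonnegative integers, $a$ and the $c_m$ are nonzero regular functions, and the modules $\langle a\rangle$, $\langle c_m\rangle$ are monomial. Then $f$ is nondegenerate on some toric modification of $(X_1,D_1)$.
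\end{lemma}
\begin{proof}
Let $M_f$ be the monomial part of $\dv f$. Let $M_a$ and $M_{c_m}$ be the divisors defined by $\langle a\rangle$ and $\langle c_m\rangle$. We use the same letters for pull-backs. Write the pull-back of $M_{c_m}+m(M+C)$ to $X_1$ as a monomial divisor $N_m$ of $(X_1,D_1)$ plus a multiple of the omitted divisor, if there is one. By Lemma~\ref{l:comparable}, choose a toric modification $(X_2,D_2)$ of $(X_1,D_1)$ on which the $N_m$ are comparable, and let $N$ be their minimum there. Then $\dv (af) \geq N$.

By Lemma~\ref{l:content}, we have $\dv a=M_a$ near the generic point of every stratum of $(X_2,D_2)$. Inequalities between Cartier divisors on a Cohen--Macaulay scheme can be checked in codimension one. Hence $\dv f$ dominates the coefficientwise maximum of $M_f$ and $N-M_a$. It will suffice to show that, near the generic point $\tau$ of any stratum, $\dv f$ equals one of these two divisors.

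Note that $X_2$ is a toric modification of $(X,D+C)$, and that $\tau$ does not lie on the omitted divisor. By Lemma~\ref{l:toric}, the image $\sigma$ of $\tau$ is the generic point of a stratum of $(X,D+C)$. If $\sigma \notin C$, this is a stratum of $(X,D)$, so $\dv f=M_f$ near $\tau$.

Assume that $\sigma \in C$. The closure of $\sigma$ is stable, being the image of a stratum of $(X_2,D_2)$. By Lemma~\ref{l:content} we may write
\[
c_m\varphi^m=u_m\mu_m, \qquad \mu_m=x^{\alpha_m}y^m, \qquad u_m \in \Oc_{X,\sigma}^\times,
\]
where the $x_i$ are local equations of the members of $D$ through $\sigma$, and $y$ is a local equation of $C$. The monomials $\mu_m$ are distinct, and $\mu_m$ is a local equation of $N_m$ at $\tau$. Choose $l$ such that $N_l=N$ near $\tau$. Then every $\mu_m/\mu_l$ is regular at $\tau$. By Lemma~\ref{l:toric}~(ii), the residue of
\[
af/\mu_l=\sum_m u_m\,\mu_m/\mu_l
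\]
at $\tau$ is nonzero. Therefore $\dv f=N-M_a$ near $\tau$.
\end{proof}

We say that a finitely generated domain $A$ with an action of $B$ is \emph{resolvable} if $(\Spec A,Y)$ has a c.i.\ resolution for every $Y$. Equivalently, any finite set of nonzero finite-dimensional submodules of $A$ can be made monomial.

\begin{proposition}
\label{p:variable}
Let $A$ be resolvable, and extend the action to $A[t]$ in such a way that $t$ is semi-invariant modulo $A$. Let $\mathfrak{p} \subset A[t]$ be a stable prime ideal with $\mathfrak{p} \cap A=0$. Then $A[t]/\mathfrak{p}$ is resolvable.
\end{proposition}
\begin{proof}
We first treat the case $\mathfrak{p}=0$. The action preserves the filtration by the degree in $t$. Let $W \subset A[t]$ be a nonzero finite-dimensional submodule, and $\deg W$ the largest degree of its elements. Choose a submodule $W^-$ of codimension one containing all elements of smaller degree, and an element $\varphi_W \in W \smallsetminus W^-$. When $\deg W' \geq \deg W>0$, Euclidean division over the fraction field $K$ of $A$ gives an identity
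\begin{equation}
\label{eq:division}
a\varphi_{W'}=\sum_m c_m\varphi_W^m, \qquad 0 \neq a \in A, \quad 0 \neq c_m \in A[t], \quad \deg c_m<\deg W.
\end{equation}
We fix one for each pair $(W',W)$.

Any finite set of such modules is contained in a finite set $\Wc$ with the following properties, for every $W \in \Wc$ of positive degree.
\begin{enumerate}[(a)]
\item The module $W^-$ is zero or belongs to $\Wc$.
\item The module generated by all the coefficients of $\varphi_W$, and the module generated by its leading coefficient, belong to $\Wc$.
\item For every $W' \in \Wc$ with $\deg W' \geq \deg W$, the modules $\langle a\rangle$ and $\langle c_m\rangle$ of \eqref{eq:division} belong to $\Wc$.
\end{enumerate}
To see this, proceed by descending induction on $n=\deg W$. Property (a) requires finitely many additions in degree $n$, since $\dim W^-<\dim W$. After that, only modules of degree smaller than $n$ are added.

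Let $S \to \Spec A$ be a c.i.\ resolution making the modules of degree zero in $\Wc$ monomial. Order the other modules by degree, and by dimension in case of equal degree. We treat them in this order, maintaining a modification $X$ of $\Spec A[t]$ and a c.i.\ pair $(X,D)$ with stable members such that:
\begin{quote}
the modules already treated are monomial, and $\varphi_{W'}$ is nondegenerate for each of the remaining modules $W'$.
\end{quote}
We start with $X=S \times \A^1$. It has this property by (b) and Lemma~\ref{l:content}.

Let $W$ be the next module, and $\dv \varphi_W=M+C$. If $W^-=0$, then $C$ is stable. We set $(X_1,D_1)=(X,D+C)$, and $W$ is monomial.

If $W^- \neq 0$, then $W^-$ defines a monomial divisor $N$. After a toric modification, $M$ and $N$ are comparable. Put $Q=\min(M,N)$ and $N'=N-Q$. The ideal generated by $W$ is $\Oc(-Q)\cdot \mathfrak{b}$, where
\[
\mathfrak{b}=\Oc(-C)+\Oc(-N').
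\]
In particular $\mathfrak{b}$ is stable, although $C$ need not be. Suppose that a member $D_j \leq N'$ meets $C$. The ideal of $C \cap D_j$ is $\mathfrak{b}+\Oc(-D_j)$, which is stable. Blow it up. The pull-back of $\mathfrak{b}$ is the product of $\Oc(-E)$ and an ideal of the same form, with $C-E$ and $N'-E$ in place of $C$ and $N'$. The strict transforms of $C$ and $D_j$ are disjoint. So the sum of the coefficients in $N'$ of the members meeting $C$ has dropped. After finitely many steps $C$ and $N'$ are disjoint. We omit the strict transform of $C$, and obtain $(X_1,D_1)$ on which $W$ is monomial.

In both cases Lemma~\ref{l:expansion} applies successively to the remaining $\varphi_{W'}$, because the modules in (c) have already been treated. This completes the inductive step, and the case $\mathfrak{p}=0$.\\

Now assume that $\mathfrak{p} \neq 0$. Let $n>0$ be the least degree of its nonzero elements. It contains a semi-invariant of degree $n$. Run the above procedure, including in $\Wc$ the line spanned by this semi-invariant, and modules generating the preimages $J_i \supsetneq \mathfrak{p}$ of the given ideals. Consider the first step at which $W^-=0$ and $\varphi_W \in \mathfrak{p}$. Then $\varphi_W$ has degree $n$, so it generates the prime ideal $\mathfrak{p}K[t]$.

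Just before this step, $X \smallsetminus |D|$ is an open subscheme of $S \times \A^1$ containing the generic point $\xi$ of $V(\mathfrak{p})$. The leading coefficient of $\varphi_W$ is semi-invariant, so by (b) it is invertible outside $|D|$. Hence $C \smallsetminus |D|$ is flat over $S$ with generic fibre $\xi$, and is therefore integral. As $C$ is Cohen--Macaulay and has no component in $|D|$, it is integral. For the same reason its strict transform $C'$ at the end of the procedure is integral, with generic point $\xi$.

Thus $C' \to \Spec A[t]/\mathfrak{p}$ is a modification. The other members of the final family restrict to a c.i.\ pair on $C'$. The monomial divisor defined by $J_i$ does not involve $C'$, so it restricts to a monomial divisor.
\end{proof}

\begin{proposition}
\label{p:triangular}
If $X$ is a projective $B$-variety, then every $(X,Y)$ has a c.i.\ resolution.
\end{proposition}
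\begin{proof}
Every finitely generated domain with an action of a triangular group is resolvable. Indeed, choose generators forming a basis of a submodule, adapted to a complete stable flag, and adjoin them one at a time using Proposition~\ref{p:variable}. Apply this to the homogeneous coordinate ring of $X$ and the group $B \times \Gm$. Restrict the result to the punctured cone, and descend it along the $\Gm$-torsor from the punctured cone to $X$.
\end{proof}

\section{Frame bundles}
\label{s:frames}
In this section $G$ is a product of general linear groups, and $X$ is a projective $G$-variety. Let $\Delta_1,\dots,\Delta_s$ be stable effective Cartier divisors, and $U$ the complement of their union. Let $W$ be a representation of $G$, and $\Ec$ an equivariant vector bundle on $X$ extending $W \otimes \Oc_U$. We consider one of the following two situations.
\begin{enumerate}[(A)]
\item There is no further structure. We set $H=\GL(W) \times \Gm^s$.
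\item The representation $W$ is trivial, and is given a complete flag which extends to a flag of subbundles of $\Ec$. We let $H \subset \GL(W) \times \Gm^s$ be the stabilizer of the flag, a triangular group.
\end{enumerate}
Let $P \to X$ be the $H$-torsor classifying isomorphisms $W \otimes \Oc \to \Ec$, compatible with the flags in case (B), together with generators of the line bundles $\Oc(\Delta_i)$. Then $P|_U=U \times H$. The group $G$ acts on the factor $H$ by left translations through $G \to \GL(W)$. The canonical section of $\Oc(\Delta_i)$ gives a function $\lambda_i$ on $P$ defining the preimage of $\Delta_i$. Its restriction to $U \times H$ is a character $\chi_i$ of $H$.

\begin{condition}
\label{cond}
Let $V \supset k$ be a valuation ring with fraction field $L$. Let $\xi \in P(V)$ be a point whose generic fibre $(x,h) \in U(L) \times H(L)$ lies over the generic point of $X$. We require that the schematic closure $\Gamma_V$ of $U_L \times \{h\}$ in $P_V$ be smooth over $V$ at the closed point of $\xi$.
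\end{condition}

\begin{proposition}
\label{p:frames}
Assume that Condition~\ref{cond} holds. Then there are a projective $(G \times H)$-variety $Z$ containing $H$ as a dense open orbit, a modification $X' \to X$ which is an isomorphism over $U$, and a \emph{smooth} equivariant morphism
\[
P \times_X X' \to Z
\]
extending the projection $U \times H \to H$. The preimage of each $\Delta_i$ is the preimage of a stable closed subscheme $Z_i \subset Z$.

If $(Z,(Z_i))$ has a c.i.\ resolution, then $(X,(\Delta_i))$ has a strong c.i.\ resolution.
\end{proposition}
\begin{proof}
The torsor $P$ is locally closed in the vector bundle $\mathcal{H}om(W \otimes \Oc,\Ec) \oplus \bigoplus \Oc(\Delta_i)$. Its closure $\overline{P}$ in the projective completion of this bundle is a projective $(G \times H)$-variety. In the same way we obtain a compactification $\overline{H}$ of $H$. Let $\Sigma \subset \overline{P}$ be the closure of $U \times \{1\}$. Define $Z$ as the closure of the image of the equivariant immersion
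\[
H \to \Hilb(\overline{P}) \times \overline{H} \times (\PP^1)^s, \qquad h \mapsto \big(\Sigma h,\,h,\,(\chi_i(h))\big).
\]
Let $Z_i$ be the fibre over $0$ of the $i$-th projection to $\PP^1$.

Let $\Gamma \subset P \times Z$ be the restriction of the universal family. It is flat over $Z$, and integral over the dense open subscheme $H$. So it is integral, and equal to the closure of the graph of $U \times H \to Z$. It follows that $\lambda_i$ coincides on $\Gamma$ with the $i$-th projection to $\PP^1$. Hence $\Delta_i$ and $Z_i$ have the same preimage in $\Gamma$, and the preimage of $H$ is exactly $U \times H$. Being $H$-stable, $\Gamma$ descends to a closed subscheme $X'$ of $P \times^H Z$. Then $X' \to X$ is a modification, an isomorphism over $U$, and $\Gamma=P \times_X X'$.

Given $\gamma \in \Gamma$, choose a valuation ring $V$ of $k(\Gamma)$ dominating $\Oc_{\Gamma,\gamma}$. By flatness, $\Gamma \times_Z \Spec V$ is the scheme $\Gamma_V$ of Condition~\ref{cond}. Thus the fibre of $\Gamma \to Z$ is smooth at $\gamma$, and this flat morphism is smooth.

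Let $(Z',D)$ be a c.i.\ resolution of $(Z,(Z_i))$. Since $H$ is a single orbit, $Z' \to Z$ is an isomorphism over $H$, and $|D|$ does not meet $H$. The scheme $\Gamma'=\Gamma \times_Z Z'$ is smooth over $Z'$ and contains $U \times H$ as a dense open subscheme. So it is integral, and carries the pulled back c.i.\ pair. It descends, with its divisors, to a closed subscheme $X''$ of $P \times^H Z'$. Since $\Gamma' \to X''$ is smooth and surjective, $X''$ is a strong c.i.\ resolution.
\end{proof}

\section{Varieties with a dense orbit}
\label{s:orbit}
Let $G$ be a product of general linear groups. Let $X$ be a projective $G$-variety in which the orbit $U$ of some rational point is open. Then $U$ is geometrically integral. Put $K=k(X)$, and fix a linearized very ample line bundle $\Lc$.

For $n \geq 1$, let $W_n$ be the vector space $H^0(X,\Lc^n)$ \emph{with the trivial action of $G$}, and choose a complete flag in it. Consider the morphism
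\begin{equation}
\label{eq:translate}
W_n \otimes \Oc_X \to k[G] \otimes \Lc^n
\end{equation}
which, at a point $x$, sends $w$ to the function $g \mapsto g^{-1}\cdot w(gx)$. It is equivariant when $G$ acts on $k[G]$ by right translations. It factors through $M \otimes \Lc^n$ for a finite-dimensional submodule $M \subset k[G]$. Over $U$ it is injective on fibres, because orbit maps are dominant. So it defines an equivariant morphism from $U$ to a flag variety of $M$.

Let $X_n \to X$ be the closure of the graph of this morphism. On $X_n$ the bundle $W_n \otimes \Oc_U$ extends, with its flag, to a subbundle $\Ec_n \subset M \otimes \Lc^n$. Evaluation at $1 \in G$ gives a morphism $\mathrm{ev} \colon \Ec_n \to \Lc^n$, extending the evaluation of sections.\\

Let $V \supset k$ be a valuation ring whose fraction field $L$ is an extension of $K$, and let $x \in X_n(V)$ be the corresponding point. Let $\eta$ be the generic point of the special fibre of $G_V$. As $G$ is open in an affine space, $\Oc_{G_V,\eta}$ is the ring of a Gauss valuation. The orbit map of $x$ embeds $L(U)$ in $L(G)$, and we obtain a valuation ring
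\[
R=L(U) \cap \Oc_{G_V,\eta}.
\]
The lattice $x^*\Ec_n \subset W_n \otimes L$ consists of the elements whose image under \eqref{eq:translate} is integral. If $e_1,\dots,e_r$ is a basis of it, the images of the $e_i$ do not vanish at $\eta$. Hence
\[
A_n(V)=V[e_2/e_1,\dots,e_r/e_1]
\]
is a subring of $R$, with fraction field $L(U)$. Its localization at the centre of $R$ does not depend on the basis.

We say that $n$ is \emph{large for $V$} if this localization is $R$. Equivalently, the homomorphism $A_n(V) \to \Oc_{G_V,\eta}$ is flat. For an extension of valuation rings $V \subset V'$ we have $A_n(V')=A_n(V) \otimes_V V'$. So $n$ is large for $V$ if and only if it is large for $V'$.

\begin{lemma}
\label{l:large}
There is an integer $n$ which is large for every $V$.
\end{lemma}
\begin{proof}
We first find $n$ for a given $V$, and may assume that $L$ is algebraically closed. Since $R$ is the restriction of a Gauss valuation, it has the same value group as $V$, and its residue field is finitely generated over that of $V$. Abhyankar's inequality, applied to $L(G)/L(U)$ and to $L(U)/L$, shows that the residual transcendence degree is $d=\dim U$. Lift a separating transcendence basis to $t_1,\dots,t_d \in R$.

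By the stability theorem, a rational function field with a Gauss valuation over an algebraically closed valued field is defectless \cite[Theorem~1.1]{Kuh}. The finite extension $L(U)/L(t_1,\dots,t_d)$ is thus unramified at $R$. So $R$ is a localization of an \'etale algebra over the Gauss valuation ring \cite[Chapitre~X]{Ray}. In particular it is a localization of some $V[f_1,\dots,f_m]$.

Write $f_j=a_j/a_0$ with $a_0,\dots,a_m \in W_n \otimes L$, for some $n$. Rescale so that $a_0$ is a primitive vector of $x^*\Ec_n$. Then all the $a_j$ lie in $x^*\Ec_n$, and $a_0/e_1$ is a unit of $R$. Thus the $f_j$ lie in the localization of $A_n(V)$, and $n$ is large for $V$. Multiplying the $a_j$ by a nonzero section of $\Lc$, the same argument shows that $n+1$ is large whenever $n$ is.

It suffices to consider valuation rings of $K$. Their Zariski--Riemann space is quasi-compact, so it remains to show that those for which $n$ is large form an open subset. Let $V$ be one of them. Choose a finitely generated $k$-algebra $S \subset V$ with fraction field $K$, over which $x$ and the basis $(e_i)$ are defined. By flattening \cite[I, 5.2.2]{RG}, we may enlarge $S$ inside $V$ so that $A=S[e_2/e_1,\dots,e_r/e_1]$ is flat over $S$. Then $A_n(V')=A \otimes_S V'$ for every valuation ring $V' \supset S$ of $K$.

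Let $\Omega \subset G_S$ be the open subset on which $e_1$ does not vanish and the resulting map to $\Spec A$ is flat. By the fibrewise criterion of flatness, $n$ is large for $V'$ if and only if $\Omega$ meets the fibre over the centre of $V'$. The image of $\Omega$ in $\Spec S$ is open, which concludes the proof.
\end{proof}

\begin{proposition}
\label{p:orbit}
With $G$ and $X$ as in this section, every $(X,Y)$ has a c.i.\ resolution.
\end{proposition}
\begin{proof}
The $Y_i$ do not meet $U$. Add the reduced complement of $U$ to the family, and blow up all its members. We may thus assume that they are Cartier divisors whose union is $X \smallsetminus U$. Take $n$ as in Lemma~\ref{l:large}. Then $X_n$ and $\Ec_n$ are in situation (B) of Section~\ref{s:frames}, and we check Condition~\ref{cond}.

The point $\xi$ provides a basis $e_1,\dots,e_r$ of $x^*\Ec_n$. Since $G$ acts trivially on $H$, the integral scheme $\Gamma_V$ is stable under $G_V$. Let $\eta' \in \Gamma_V$ be the image of $\eta$ under the orbit map of $\xi$. Applying $\mathrm{ev}$ to the universal frame gives sections of $\Lc^n$ on $P$, which restrict to $e_1,\dots,e_r$ on $U_L \times \{h\}$. They do not vanish at $\eta'$. Hence $\Oc_{\Gamma_V,\eta'}$ contains $A_n(V)$. It is dominated by $R$, so it equals $R$.

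Therefore $G_V \to \Gamma_V$ is flat at $\eta$, and $\Gamma_V$ is smooth over $V$ at $\eta'$ by \cite[17.7.7]{EGA}. The smooth locus is stable under $G_V$, so it contains the closed point of $\xi$.

We may now apply Proposition~\ref{p:frames}. The group $H$ is triangular and $G$ acts trivially on $Z$, so the required resolution of $Z$ is given by Proposition~\ref{p:triangular}.
\end{proof}

\section{Equivariant resolution}
\label{s:main}
\begin{theorem}
\label{th:main}
Let $G$ be an affine group scheme of finite type over a field, and $X$ a $G$-variety. Let $Y_1,\dots,Y_s$ be stable closed subschemes such that $U=X \smallsetminus \bigcup Y_i$ is nonempty and regular. Then $(X,Y)$ has a strong c.i.\ resolution.
\end{theorem}

We begin with the essential case.

\begin{proposition}
\label{p:tube}
The theorem holds when $G=\GL_n$, the variety $X$ is projective, and $U$ is smooth over $k$.
\end{proposition}
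\begin{proof}
Embed $X$ equivariantly in $\PP^m$. Let $W$ be the representation of linear forms, and $d=\dim X$. Let $I$ be the product of the ideals $I_i$ of the $Y_i$. As $U$ is smooth, the $d$-th Fitting ideal of $\Omega_{X/k}$ contains $I^c$ for some $c \geq 1$. Put $N=c+1$.

On the blow-up $X_1$ of $I$, each $Y_i$ becomes a Cartier divisor $\Delta_i$. Let $\Delta$ be their sum, and $\mathcal{K}$ the kernel of $W \otimes \Oc \to \Oc(1)$. Define
\[
\Ec=W \otimes \Oc+\mathcal{K}(N\Delta) \ \subset\ W \otimes \Oc(N\Delta).
\]
This is an equivariant vector bundle on $X_1$ extending $W \otimes \Oc_U$, and evaluation extends to a morphism $\mathrm{ev} \colon \Ec \to \Oc(1)$. We check Condition~\ref{cond} in situation (A).

Let $x \in X_1(V)$ be the image of $\xi$. Let $\pi_i$ generate $I_iV$, and put $\pi=\prod \pi_i$. If $\pi$ is a unit, then $\Gamma_V$ coincides with $U_V$ near $\xi$, and is smooth there. Assume that $\pi$ is not a unit. Choose a basis $\ell_0,\dots,\ell_m$ of $W \otimes V$ such that $\ell_1,\dots,\ell_m$ is a basis of $x^*\mathcal{K}$. In the coordinates $y_j=\ell_j/\ell_0$, the image of $x$ in $X(V)$ is the origin.

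The linear parts of the equations of $X_V$ present the $V$-module $x^*\Omega_{X/k}$, which has rank $d$. By the theory of elementary divisors, we may choose the $\ell_j$ so that $X_V$ satisfies equations
\[
f_j=\alpha_jy_j+(\text{terms of degree} \geq 2), \qquad 1 \leq j \leq m-d,
\]
where $\alpha_j$ divides $\pi^c$. Substitute $y=\pi^Nz$. The polynomials
\[
g_j(z)=f_j(\pi^Nz)/(\alpha_j\pi^N)
\]
have coefficients in $V$, and $g_j \equiv z_j$ modulo $\pi$. They define a $V$-scheme $T$ which is smooth of relative dimension $d$ along the section $z=0$. Let $O$ be its local ring at the closed point of this section. It is a domain. We claim that $O$ is the local ring of $\Gamma_V$ at the closed point $\gamma$ of $\xi$.

Near the origin, $X_L$ is a closed subscheme of $T_L$, and both are smooth of dimension $d$. So they coincide there, and $y=\pi^Nz$ defines a morphism $\Spec O \to X$. It is congruent to the constant morphism $x$ modulo $\pi^N$. Thus $I_iO+\pi^NO=\pi_iO$, and $I_iO=\pi_iO$ by Nakayama's lemma, because $N \geq 2$. The morphism therefore lifts to $X_1$.

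The pull-back of $\Ec$ to $O$ is spanned by $\ell_0$ and the elements $\pi^{-N}(\ell_j-y_j\ell_0)=\pi^{-N}\ell_j-z_j\ell_0$. So it has the basis
\[
b_0=\ell_0, \qquad b_j=\pi^{-N}\ell_j \quad (1 \leq j \leq m),
\]
which does not depend on $z$. Translating by an element of $H(V)$, we may assume that $\xi$ is the frame $(b_j,\pi_i^{-1})$. The same formulas define a frame over $O$, that is, a morphism $\Spec O \to P_V$. It sends the generic point into $U_L \times \{h\}$, hence factors through $\Gamma_V$. It restricts to $\xi$ on $z=0$.

Conversely, the functions $z_j=\mathrm{ev}(b_j)/\mathrm{ev}(b_0)$, formed with the universal frame, are regular on $\Gamma_V$ near $\gamma$ and vanish at $\gamma$. They satisfy the equations $g_j$, because they do so on the schematically dense open subscheme $U_L$. We obtain local homomorphisms in both directions between $O$ and $\Oc_{\Gamma_V,\gamma}$. They are mutually inverse, since this holds over $U_L$. The claim follows, and Condition~\ref{cond} holds.

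Apply Proposition~\ref{p:frames}. The group $G \times H$ is a product of general linear groups, and the orbit of $1 \in H$ is open in $Z$. So the required resolution of $Z$ is given by Proposition~\ref{p:orbit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Assume first that $G=\GL_n$. Replace $X$ and the $Y_i$ by their schematic closures in a projective space, and add the reduced boundary to the family $Y$. This does not change $U$, so we may assume that $X$ is projective.

Every representation of $\GL_n$ embeds in a sum of regular representations, hence in a finite-dimensional one defined over the prime field $k_0$. So $X \subset \PP_k$, for a projective space $\PP$ with a linear action over $k_0$. The subschemes $X$ and $Y_i$ descend to a finitely generated subfield of $k$, and the descent of $U$ is regular. Write this subfield as $k_0(S)$, with $S$ integral and projective over $k_0$. Take schematic closures in $S \times \PP$, and add to the family the reduced singular locus of the closure of $X$.

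As $k_0$ is perfect, Proposition~\ref{p:tube} applies over $k_0$. Pull the resolution back along $\Spec k \to S$, which is a localization followed by a field extension. We obtain a c.i.\ pair $(X',D)$, projective over $X$, with $X' \smallsetminus |D|=U$. The complement of a Cartier divisor is schematically dense, so $X'$ is integral. This proves the theorem for $\GL_n$.\\

In general, embed $G$ in $\GL_n$. The scheme $\widetilde{X}=\GL_n \times^G X$ is locally closed in a projective bundle over $\GL_n/G$, and is a $\GL_n$-variety. The projection $\GL_n \times X \to \widetilde{X}$ is faithfully flat, so $\GL_n \times^G U$ is regular. Let $\widetilde{X}'$ be a strong c.i.\ resolution for the subschemes $\GL_n \times^G Y_i$, and let $X'$ be its fibre over the base point of $\GL_n/G$.

The morphism $\GL_n \times X' \to \widetilde{X}'$ is a base change of the flat morphism of smooth schemes $\GL_n \to \GL_n/G$, so its fibres are local complete intersections. Hence $\GL_n \times X'$, and then $X'$, is a c.i.\ pair for the restricted divisors. The complement of these divisors in $X'$ is $U$, so $X'$ is integral. It is a strong c.i.\ resolution of $(X,Y)$.
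\end{proof}

\begin{example}
\label{ex:cusp}
In characteristic $p$, the group $\alpha_p$ acts on the plane curve $y^{p+1}=x^p$ by translation of $x$. The normalization is the line with coordinate $t=x/y$, and $y=t^p$. The derivation $\partial/\partial x$ sends $t$ to $t^{-p}$, so the action does not lift. Thus one cannot require $X'$ to be normal in Theorem~\ref{th:main}.
\end{example}

\section{Applications}
\begin{proposition}
Every regular $G$-variety $U$ is equivariantly isomorphic to $X \smallsetminus |D|$, where $X$ is a projective $G$-variety and $(X,D)$ is a c.i.\ pair with stable members.
\end{proposition}
\begin{proof}
Let $\overline{U}$ be the closure of $U$ in the projective space of a representation, and $\partial$ its reduced boundary. The schematic image of $G \times \partial \to \overline{U}$ is a stable closed subscheme with support $\partial$. Apply Theorem~\ref{th:main} to it.
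\end{proof}

This applies to every homogeneous space $G/G_0$ of a smooth connected group, the subgroup scheme $G_0$ being arbitrary. It also gives a $(G \times G)$-equivariant compactification of any smooth connected group $G$, for example a wound unipotent or a pseudo-reductive one. By twisting, one obtains compactifications of all its torsors.\\

We write $K_0^G(X)$ for the Grothendieck group of equivariant coherent sheaves, and $K_0^G(X)_{(d)}$ for the subgroup generated by those supported in dimension at most $d$.

\begin{proposition}
\label{p:generation}
Let $G$ be smooth and connected, and $X$ a $G$-variety. The group $K_0^G(X)_{(d)}$ is generated by the classes $f_*[\Ec]$, where $f \colon Z \to X$ is equivariant and projective, $Z$ is a local complete intersection $G$-variety of dimension at most $d$, and $\Ec$ is an equivariant vector bundle on $Z$.
\end{proposition}
\begin{proof}
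By d\'evissage it suffices to consider an equivariant sheaf $\mathcal{F}$ on a stable closed subvariety $Z_0$ of dimension at most $d$. Over the open subset where $\mathcal{F}$ is locally free, it defines a section of a Grassmannian of quotients of $\mathcal{F}$. The closure of this section is a modification of $Z_0$. Apply Theorem~\ref{th:main} to this closure and its reduced singular locus. We obtain $Z$, and let $\Ec$ be the tautological quotient. Then $f_*[\Ec]-[\mathcal{F}]$ lies in $K_0^G(X)_{(d-1)}$, and we conclude by induction on $d$.
\end{proof}

\begin{remark}
For the trivial group one may take $\mathcal{F}=\Oc_{Z_0}$ and $\Ec=\Oc_Z$, and $X$ may be any quasi-projective scheme. So the hypothesis of being ``generated by $p$-regular classes'' in \cite{Hau} always holds. It can be removed from the decomposition of the Adams operation \cite[Theorem~6.2]{Hau} and from the degree formula \cite[Section~8]{Hau}.
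\end{remark}

Finally, call a c.i.\ resolution $(X',D)$ \emph{smooth} if $X'$ and all the intersections of members of $D$ are smooth over $k$.

\begin{theorem}
\label{th:reduction}
Let $k$ be a perfect field. The following statements are equivalent.
\begin{enumerate}[(i)]
\item For every smooth group $G$, every $(X,Y)$ as in Theorem~\ref{th:main} has a strong smooth resolution.
\item For every triangular group $B$, and every projective $B$-variety $Z$ containing $B$ as a dense open orbit, every $(Z,Y)$ has a smooth resolution.
\end{enumerate}
\end{theorem}
\begin{proof}
Statement (ii) follows from (i) after adding $Z \smallsetminus B$ to the family $Y$. Assume (ii). In Proposition~\ref{p:frames}, resolutions are transferred along smooth morphisms, so a smooth resolution of $Z$ gives a strong smooth resolution of $X$. Using (ii) in place of Proposition~\ref{p:triangular}, we obtain the smooth versions of Propositions~\ref{p:orbit} and \ref{p:tube}. In the proof of Theorem~\ref{th:main}, the descent to the prime field is not needed, because $k$ is perfect. The morphism $\GL_n \to \GL_n/G$ is smooth, because $G$ is smooth. That proof therefore gives (i).
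\end{proof}

\end{document}
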